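\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Pressure metrics for Blaschke products]{Pressure metrics for Blaschke products and the completion of the main cardioid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a bounded factor, McMullen's pressure (or Weil--Petersson) metric on the space of quadratic Blaschke products. This proves a conjecture of Ivrii, and shows that the metric completion of the main cardioid adds exactly its parabolic boundary points. Our lower bound holds in every degree. We also show that in degree at least three the metric is incomplete, has infinite diameter and is not K\"ahler.
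\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We estimate the pressure metric $\PP$ on the space $\B_d$ of degree $d$ Blaschke products which fix the origin. The multiplier $a$ at the origin identifies $\B_2$ with the unit disk $\D$, and hence with the main cardioid of the Mandelbrot set. In this case we show that the ratio of $\PP$ to the hyperbolic metric is determined, up to a bounded factor, by the shape of the torus $\mathbb C^*/\langle a\rangle$. The same torus bounds $\PP$ from below in every degree.

McMullen \cite{mcmullen} introduced $\PP$ as the counterpart in complex dynamics of the Weil--Petersson metric, and showed that it computes the second derivative of the Hausdorff dimension of Julia sets of matings. The classical metric is K\"ahler (Ahlfors \cite{ahlfors}) and incomplete (Wolpert \cite{wolpert}). Its completion consists of noded surfaces (Masur \cite{masur}), and it is quasi-isometric to the pants graph (Brock \cite{brock}). McMullen asked how much of the classical picture survives, and in particular whether $\PP$ is K\"ahler and whether it is incomplete.

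Ivrii \cite{ivrii} proposed a precise picture in degree two. If $a=e^{2\pi i\nu}$, let
$$\hgt(a)=\max\{\Im \gamma(\nu)\ |\ \gamma\in \mathsf{SL}(2,\mathbb Z)\}.$$
His \emph{model metric} is, up to a bounded factor, any continuous conformal metric $\rho$ on $\D$ such that
$$\rho=\hgt(a)^{-1/4}\,\frac{|da|}{1-|a|^2}\qquad\text{when } |a|\ge \tfrac12 .$$
He proved that $\PP\le C\rho^2$ on $\B_2$, and that the reverse inequality holds where $\hgt(a)$ is sufficiently large. It follows that each root of unity contributes a point to the completion. He conjectured that $\PP$ and $\rho^2$ are comparable everywhere, and that the completion contains no other points. What is missing is a lower bound as $a$ approaches the circle with bounded height, for example along a radius whose angle is of bounded type.

The difficulty is that a Blaschke product with $|a|$ close to $1$ is close to a rotation on most of the circle, so the usual finite coding gives no uniform estimates. Bray, Canary and Kao \cite{BCK} met a similar difficulty for quasifuchsian groups with parabolics. Building on Stadlbauer \cite{stadlbauer}, Ledrappier--Sarig \cite{LS} and Kao \cite{kao}, they record a whole excursion into a cusp as one letter of a countable alphabet, and then control an analytically varying roof function letter by letter. In our proof of the upper bound, we similarly clump the long passages during which an orbit follows the rotation.

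\begin{thm*}[Theorem \ref{main}]
For every $d\ge2$ there exists $c_d>0$ so that if $X\in T_f\B_d$ and $\dot a$ is the derivative of the multiplier along $X$, then
$$\PP(X,X)\ge c_d\,\rho(\dot a)^2.$$
If $d=2$, then $\PP$ is comparable to $\rho^2$.
\end{thm*}

We obtain analogues of the theorems of Masur and Brock.

\begin{cor*}[Corollary \ref{completion}]
The metric completion of $(\B_2,\PP)$ is obtained by adding exactly one point for each root of unity. It is quasi-isometric to the quotient of the Farey graph by integer translations.

For every $d\ge 2$, the space $(\B_d,\PP)$ has infinite diameter, and along any Cauchy sequence the multiplier converges to a point of $\D$ or to a root of unity.
\end{cor*}

Our description of the roof function also answers McMullen's two questions in higher degree.

\begin{thm*}[Theorem \ref{higher}]
If $d\ge3$, then $\PP$ is a Hermitian metric on $\B_d$ which is incomplete and is not K\"ahler.
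\end{thm*}

Concretely, the derivative of the roof function along $X$ is $2\Re\psi$, where $\psi=u\circ f-u$ for a holomorphic function $u$ on $\D$. The form $\PP(X,X)$ is an explicit multiple of the squared Hardy norm of $\psi$, see Proposition \ref{roof}. The multiplier determines a lattice in $\mathbb C$, whose shortest vector has length $s$. We clump symbols into letters of mean length about $1/s$, and show that the cohomological equation of the clumped system can be solved with uniform bounds, see Proposition \ref{transfer}. This is the main step. It controls $u$ on a large subdisk, and a residue computation then recovers $\dot a$.

\medskip\noindent
{\bf Other viewpoints:} The presentation of the derivative of the roof function as a holomorphic coboundary, and the resulting Hermitian property of $\PP$, are due to McMullen \cite{mcmullen}. Orthogonality relations for iterates of inner functions are exploited by Nicolau and Soler i Gibert \cite{NS}, and Ivrii and Urba\'nski \cite{IU} study the thermodynamic formalism of inner functions through composition operators. The upper bound in degree two is Ivrii's. He proves it by estimating the supports of invariant Beltrami differentials, and we include a different proof in Section \ref{returns}. Pressure metrics on other spaces of rational maps, in the spirit of Bridgeman \cite{bridgeman}, are studied by He and Nie \cite{HN} and by He, Lee and Park \cite{HLP}. We do not determine the completion when $d\ge3$, and we do not address curvature or geodesic convexity.

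\section{Background}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ depending only on the degree, and $A\asymp B$ if $A\lesssim B\lesssim A$.

\subsection{Blaschke products}
The space $\B_d$ consists of the maps
$$f(z)=z\,b(z),\qquad b=\frac{P}{P^*},\qquad P(z)=\prod_{j=1}^{d-1}(z-a_j),\qquad P^*(z)=\prod_{j=1}^{d-1}(1-\bar a_jz),$$
where $a_j\in\D$. The coefficients of $P$ are global real analytic coordinates. The \emph{multiplier} is $a=P(0)$, and we put $\e=-\log|a|$.

We write $z=e^{i\zeta}$ and $f(e^{i\zeta})=e^{iF(\zeta)}$, and identify the unit circle with $\T=\mathbb R/2\pi\mathbb Z$. If $y\in\T$, then $|y|$ is its distance to $0$. \emph{Primes always denote the derivative $d/d\zeta=iz\,d/dz$}, while $\partial$ denotes $d/dz$. Thus
\begin{equation}\label{derivative}
F'=\frac{z\,\partial f}{f}=1+\sum_{j=1}^{d-1}\frac{(1-|a_j|^2)\,z}{(z-a_j)(1-\bar a_jz)} .
\end{equation}
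On $\T$ the summands are Poisson kernels, so $f$ is expanding there. It preserves the Lebesgue probability measure $m$. Let $\chi(f)=\int\log F'\,dm$. Jensen's inequality gives $\chi(f)\le\log d$, with equality for $f=z^d$.

Notice that $1-|a_j|\le\e$ and $\sum(1-|a_j|^2)\le2\e$. The Poisson kernel of $a_j$ is $O(\e/y^2)$ at distance $y$ from $\arg a_j$. Therefore
\begin{equation}\label{basic}
\chi(f)\lesssim\sqrt\e\qquad\text{and}\qquad 1-|b(z)|^2\lesssim\frac{\e}{1-|z|}\quad\text{for } z\in\D .
\end{equation}
If $1-|z|\ge4\e$, then \eqref{derivative} gives
\begin{equation}\label{nearlinear}
|F'-1|\lesssim\frac{\e|z|}{(1-|z|)^2}\qquad\text{and}\qquad |F''|\lesssim\frac{\e|z|}{(1-|z|)^3}.
\end{equation}

The \emph{transfer operator} $Lg(x)=\sum_{F(y)=x}g(y)/F'(y)$ is the adjoint of the isometry $g\mapsto g\circ f$ of $L^2(m)$, and $L1=1$. We write $\|\cdot\|$ for the norm of $L^2(m)$ and of the Hardy space $H^2$. The space $L^2(m)$ is the orthogonal sum of the constants, the functions in $H^2$ which vanish at $0$, and their conjugates. Composition with $f$ preserves each summand, so $L$ does as well. If $k_z(w)=1/(1-\bar zw)$ is the reproducing kernel of $H^2$, then $Lk_z=k_{f(z)}$.

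We will use three classical results, see \cite{shapiro} and \cite{GM}.
\begin{itemize}
\item (Littlewood) If $\Psi:\D\to\D$ is holomorphic and $\Psi(0)=0$, then $\|g\circ\Psi\|\le\|g\|$ for all $g\in H^2$.
\item (Julia) If $B$ is a finite Blaschke product, $|x|=1$ and $0<r<1$, then
$$\frac{|B(x)-B(rx)|^2}{1-|B(rx)|^2}\le|\partial B(x)|\,\frac{1-r}{1+r}.$$
\item (Beurling) There exists $c>0$ with the following property. Let $G\ge0$ be continuous and subharmonic on a closed disk of radius $2r$. If $G$ vanishes on a connected set joining the boundary to a point within $r$ of the center, then its value at the center is at most $(1-c)\max G$.
\end{itemize}

\subsection{The pressure form}
Let $f_c$ be a smooth path in $\B_d$ through $f=f_0$ with tangent vector $X$. Dots denote derivatives in $c$ at $c=0$. There are unique homeomorphisms $h_c$ of $\T$ near the identity with $h_c\circ F=F_c\circ h_c$. Both $h_c$ and the \emph{roof function} $\tau_c=\log F_c'\circ h_c$ vary smoothly in a space of H\"older functions, see \cite{mcmullen}. Put $U=\dot h$ and $\varphi=\dot\tau$. Then
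\begin{equation}\label{twisted}
\dot F=U\circ F-F'U,\qquad U=-\sum_{n\ge0}\frac{\dot F\circ F^n}{(F^{n+1})'},\qquad \varphi=\frac{\dot F'+F''U}{F'} .
\end{equation}
The series is the only bounded solution of the first equation. The \emph{pressure form} is
$$\PP(X,X)=\frac{\operatorname{Var}(\varphi,m)}{\chi(f)},\qquad\text{where}\qquad
\operatorname{Var}(\varphi,m)=\lim_{n\to\infty}\frac1n\Big\|\sum_{j<n}\varphi\circ f^j\Big\|^2 .$$
It is a smooth Riemannian metric, and is a constant multiple of McMullen's Weil--Petersson metric \cite{mcmullen}. It is unchanged if the maps $f_c$ are conjugated by rotations.

\subsection{The model metric}
If $a\ne0$, write $a=e^{2\pi i\nu}$, where $2\pi\nu=\theta+i\e$. The lattice $\LL=2\pi(\mathbb Z+\nu\mathbb Z)$ has covolume $2\pi\e$. Let $s$ be the length of its shortest non-zero vector and let
$$t=\e/s.$$
Then $\hgt(a)=2\pi\e/s^2\ge\sqrt3/2$. So if $\e\le\frac12$, we have
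\begin{equation}\label{scales}
\e\le s\lesssim\sqrt\e,\qquad \sqrt\e\lesssim t\le1,\qquad \rho^2\asymp s\,\e^{-5/2}|da|^2 .
\end{equation}
A reduced basis of $\LL$ spans a fundamental parallelogram $\Pi$, with a vertex at $0$, of diameter at most $C_0t$, where $C_0$ is an absolute constant.

We record the elementary geometry of $\rho$, compare \cite{ivrii}.

\begin{lemma}\label{model}
The completion of $(\D,\rho)$ is obtained by adding one point for each root of unity, with the horoballs based there as a neighborhood basis. It is quasi-isometric to the quotient of the Farey graph by integer translations, and has infinite diameter.
\end{lemma}

\begin{proof}
Consider the $\mathsf{SL}(2,\mathbb Z)$-invariant metric $\hgt^{-1/4}|d\nu|/\Im\nu$ on the upper half-plane. The set $\{\hgt>1\}$ is the disjoint union of the Ford horoballs. In the horoball at $\infty$ the metric is $(\Im\nu)^{-5/4}|d\nu|$. High horizontal segments are arbitrarily short, so in each horoball the set $\{\hgt\ge Y\}$ has diameter at most $8Y^{-1/4}$.

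The function $\hgt^{-1/4}$ is Lipschitz, so it converges along each Cauchy sequence. If the limit is positive, the sequence is Cauchy for the hyperbolic metric. If the limit is zero, the sequence eventually lies in a single horoball, since the sets $\{\hgt\ge2\}$ in distinct horoballs are a definite distance apart. All such sequences in a given horoball are equivalent.

Every point is a bounded distance from a Ford horoball, these horoballs have bounded diameter, and they touch exactly when their base points are Farey neighbors. Conversely, a sufficiently short path either stays in one horoball or has bounded hyperbolic length. Horoballs at bounded hyperbolic distance have bounded Farey distance, since there are finitely many orbits of such pairs. So the half-plane is quasi-isometric to the Farey graph.

Now pass to the quotient by $\nu\mapsto\nu+1$. There our metric is comparable to $\rho$ on $\{|a|\ge\frac12\}$, and the complement of this set is bounded in both metrics. The quotient graph has infinite diameter, because translations preserve the Farey distance to $\infty$.
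\end{proof}

\section{Roof functions for Blaschke products}

Let $\mathcal R$ be the space of rational functions $N/(PP^*)$, where $N$ is a polynomial of degree at most $2d-2$. These are the rational functions whose poles are bounded, with multiplicity, by the zeros and poles of $b$. So $\mathcal R$ contains $1$ and $F'$, and is invariant under $R\mapsto R^\dagger$, where $R^\dagger(z)=\overline{R(1/\bar z)}$. The map
$$X\mapsto\dot F=-i\big(\dot P/P-\dot P^*/P^*\big)$$
is injective. By a dimension count, it identifies $T_f\B_d$ with the elements of $\mathcal R$ which are real on $\T$ and have mean zero.

Since $U$ is real and H\"older, $U=W+\overline W$ on $\T$ for a function $W$ which is holomorphic on $\D$ and continuous on $\overline\D$. Define
$$u=W',\qquad \psi=u\circ f-u,\qquad R=W\circ f-F'W .$$
The functions $u$ and $\psi$ are holomorphic on $\D$ and vanish at $0$. The next proposition collects the properties of the roof function that we need.

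\begin{proposition}\label{roof}
Let $X\in T_f\B_d$.
\begin{enumerate}
\item The function $R$ lies in $\mathcal R$, $\dot F=R+R^\dagger$, and $R'=F'\psi-F''W$ on $\D$. If $a\ne0$, then $R(0)=0$ and $R(\infty)=i\,\overline{\dot a/a}$.
\item The function $\psi$ is continuous on $\overline\D$, $\varphi=\psi+\overline\psi$ on $\T$, and $L\psi=0$.
\item The functions $\psi\circ f^n$ are pairwise orthogonal, and
$$\PP(X,X)=\frac{\|\varphi\|^2}{\chi(f)}=\frac{2\|\psi\|^2}{\chi(f)} .$$
\item If $K\in H^2$, then $|\langle\psi,K\rangle|^2\le(\|K\|^2-\|LK\|^2)\,\|\psi\|^2$. In particular,
\begin{equation}\label{pointwise}
|\psi(z)|^2\lesssim\frac{\e|z|^2}{(1-|z|)^3}\,\|\psi\|^2 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Since $F'$ is real on $\T$, equation \eqref{twisted} gives $R=\dot F-\overline R$ there. So by Morera's theorem $R$ extends to a rational function, equal to $\dot F-R^\dagger$ outside the disk. Its poles in $\D$ are bounded by those of $F'$, and hence $R\in\mathcal R$. The formula for $R'$ follows by differentiation. If $a\ne0$, then $F'=1$ at $z=0$, so $R(0)=0$ and $R(\infty)=\dot F(\infty)$. Since $b(\infty)=1/\bar a$ and $i\dot F=\dot b/b$, this proves (1).

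Near $\T$ we have $\psi=(R'+F''W)/F'$, so $\psi$ is continuous on $\overline\D$. Adding the conjugate and using \eqref{twisted} gives $\varphi=\psi+\overline\psi$. Every $f_c$ preserves $m$, so
$$\sum_{F(y)=x}e^{-\tau_c(y)}=1$$
for all $x$ and $c$. Differentiating gives $L\varphi=0$. Since $L$ preserves the three summands of $L^2(m)$, also $L\psi=0$. This proves (2), and (3) follows because $L$ is the adjoint of an isometry.

The function $\psi$ is orthogonal to $(LK)\circ f$, and $\|K-(LK)\circ f\|^2=\|K\|^2-\|LK\|^2$. This gives the first inequality in (4). For $K=k_z$, we have
$$\|K\|^2-\|LK\|^2=\frac1{1-|z|^2}-\frac1{1-|f(z)|^2}\le\frac{|z|^2(1-|b(z)|^2)}{(1-|z|^2)^2},$$
so \eqref{pointwise} follows from \eqref{basic}.
\end{proof}

Adding a constant $c$ to $W$ adds $c(1-F')$ to $R$, and does not change $u$ or $\psi$. If $a\neq 0$, it does not change $R(0)$ or $R(\infty)$ either. If $\psi=0$, then $u$ is $f$-invariant and hence zero. In that case $\dot F$ is a multiple of $1-F'$ with mean zero, so $X=0$.

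Replacing $W$ by $iW$ replaces $R$ by $iR$. After adding a real multiple of $1-F'$, the function $iR+(iR)^\dagger$ has mean zero, and so defines a tangent vector $JX$ with $\psi_{JX}=i\psi_X$. This is the usual complex structure on $\B_d$. Indeed, the nearby rational maps which are conformally conjugate to $f$ on the basin of $0$ form a Bers slice. Its tangent vectors are the functions $ifR$, and its identification with $\B_d$ has derivative $R\mapsto R+R^\dagger$. We recover the following fact from \cite{mcmullen}.

\begin{corollary}\label{hermitian}
The form $\PP$ is Hermitian with respect to $J$. If $d=2$, it is conformal in the coordinate $a$.
\end{corollary}

\begin{proof}
The first claim follows from Proposition \ref{roof}(3). By Proposition \ref{roof}(1), $J$ multiplies $\overline{\dot a}$ by $i$ when $a\ne0$. The second claim follows, using continuity at $a=0$.
\end{proof}

\section{Clumping near a rotation}\label{clumping}

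In this section we assume that $0<\e\le\e_0$, where $\e_0\le\frac12$ is a sufficiently small constant. We first show that $f$ is linearizable up to distance about $t$ from the circle.

\begin{lemma}\label{linearization}
There is a constant $M\ge1$ with the following property. There exists a univalent map $\Psi:\D\to\D$ with $\Psi(0)=0$ and $f(\Psi(w))=\Psi(aw)$, so that every $z$ with $|z|\le e^{-Mt}$ has the form $z=\Psi(w)$ with $|w|\le e^{-t}$. Moreover, $Mt\ge\sqrt\e$.
\end{lemma}

\begin{proof}
By \eqref{nearlinear}, there exists $\eta\asymp\sqrt\e$, with $\eta\ge\sqrt\e$, so that $|F'-1|\le\frac12$ on the half-plane $\Im\zeta>\eta$. There $F$ is single-valued, commutes with translation by $2\pi$, and is injective since $\Re F'>0$. So $f$ is univalent on $\Omega=\{|z|<e^{-\eta}\}$, which it maps into itself.

The Koenigs function $\Phi=\lim a^{-n}f^n$ is holomorphic on $\D$, satisfies $\Phi\circ f=a\Phi$, and is therefore univalent on $\Omega$. Multiply $\Phi$ by a constant so that the bounded domain $V=\Phi(\Omega)$ contains $\D$ and has $1$ on its boundary. Let $\Psi:\D\to\Omega$ be the inverse of $\Phi$.

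Let $G$ be the Green function of $V$ with pole at $0$, extended by zero. Then $G(\Phi(z))=-\log|z|-\eta$ on $\Omega$. If $G_0$ is the maximum of $G$ on the unit circle, the maximum principle gives
$$G(w)\le G_0+\log^+(1/|w|).$$
Since $aV\subset V$, none of the points $a^{-n}$ with $n\ge0$ lies in $V$. So, in the coordinate $w=e^{i\omega}$, the complement of $V$ contains every point of $\LL$ in the closed lower half-plane. It therefore comes within $2C_0t$ of every real $\omega$. Its components in the $\omega$-plane are unbounded, because $\mathbb C\setminus V$ is connected and unbounded.

Apply Beurling's estimate in the disk of radius $4C_0t$ about a real point where $G=G_0$. We obtain $G_0\le(1-c)(G_0+4C_0t)$, so $G_0\lesssim t$. Since $\eta\lesssim t$ by \eqref{scales}, there is a constant $M$ with $Mt>\eta+G_0+t$. If $|z|\le e^{-Mt}$, then $G(\Phi(z))>G_0+t$, and hence $|\Phi(z)|<e^{-t}$.
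\end{proof}

We now clump. The map $f$ is coded by the full shift on $d$ symbols. We take the finite words as the letters of a countable alphabet, and choose the length $n\ge 0$ of a letter with probability $(1-\lambda)\lambda^n$, where
$$\lambda=e^{-s}.$$
A letter of length $n$ acts as $f^n$, and the holomorphic part of the derivative of its roof function is $\sum_{j<n}\psi\circ f^j=u\circ f^n-u$. Averaging over $n$ gives the cohomological equation
\begin{equation}\label{cohomological}
\mathcal Mu-u=g,\qquad \mathcal Mu=(1-\lambda)\sum_{n\ge0}\lambda^n\,u\circ f^n,\qquad g=\sum_{j\ge0}\lambda^{j+1}\psi\circ f^j .
\end{equation}
The reason for this choice of $\lambda$ is that one letter spreads an orbit evenly around the disk, in the following sense.

\begin{lemma}\label{spread}
If $h$ is a positive harmonic function on $\D$ and $|w|\le e^{-t}$, then
$$\sum_{n\ge0}\lambda^nh(a^nw)\lesssim\frac{h(0)}s .$$
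\end{lemma}

\begin{proof}
We may assume that $w=e^{i\omega}$ with $\Im\omega\ge t$. Consider the parallelograms
$$\Pi_n=\omega+2\pi n\nu+2iC_0t+\Pi,\qquad n\ge0 .$$
They have area $2\pi\e$ and disjoint interiors in the cylinder $\mathbb C/2\pi\mathbb Z$. Each point of $\Pi_n$ is within bounded hyperbolic distance of $\omega+2\pi n\nu$ in the upper half-plane. So, by Harnack's inequality, $h(a^nw)\lesssim h(e^{i\zeta})$ for $\zeta\in\Pi_n$. For such $\zeta$ we also have $0\le\Im(\zeta-\omega)\le n\e+3C_0t$, so
$$\lambda^n=e^{-n\e/t}\lesssim e^{-\Im(\zeta-\omega)/t}.$$
The mean of $h(e^{i\zeta})$ over each horizontal circle is $h(0)$. Integrating over the $\Pi_n$, we find that the sum is at most a constant times
$$\frac{h(0)}\e\int_0^\infty e^{-y/t}\,dy=\frac{h(0)}s .\qedhere$$
\end{proof}

\begin{proposition}\label{transfer}
If $|z|\le e^{-Mt}$, then $|u(z)|\lesssim s^{-1/2}\|\psi\|$.
\end{proposition}

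\begin{proof}
Write $z=\Psi(w)$ with $|w|\le e^{-t}$, and let $z_n=f^n(z)=\Psi(a^nw)$. By \eqref{cohomological}, it suffices to bound $\mathcal Mu(z)$ and $g(z)$.

By orthogonality and Littlewood's theorem,
$$\|g\circ\Psi\|^2\le\|g\|^2\le\frac{\|\psi\|^2}{1-\lambda^2}\lesssim\frac{\|\psi\|^2}s .$$
Let $u_k$ and $g_k$ be the Taylor coefficients of $u\circ\Psi$ and $g\circ\Psi$. Then $u_0=0$, and \eqref{cohomological} gives
$$u_k=-\frac{1-\lambda a^k}{\lambda(1-a^k)}\,g_k\qquad\text{for } k\ge1 .$$
The point $2\pi k\nu$ has distance at least $s$ from $2\pi\mathbb Z$, so $|1-a^k|\gtrsim s$. Since $|1-\lambda a^k|\le|1-a^k|+s$, we get $|u_k|\lesssim|g_k|$. Therefore $\|u\circ\Psi\|\lesssim s^{-1/2}\|\psi\|$.

The function $|u\circ\Psi|$ is bounded by the Poisson integral $h$ of its boundary values, and $h(0)\le\|u\circ\Psi\|$. Lemma \ref{spread} then gives
$$|\mathcal Mu(z)|\lesssim h(0)\lesssim s^{-1/2}\|\psi\| .$$

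Now let $K=\sum_{n\ge0}\lambda^nk_{z_n}$, so that $g(z)=\lambda\langle\psi,K\rangle$. We have $\lambda LK=K-k_z$, so $\|LK\|\ge\|K-k_z\|$. Hence
$$\|K\|^2-\|LK\|^2\le2\Re\langle K,k_z\rangle=2\sum_{n\ge0}\lambda^n\Re\frac1{1-\bar z\,\Psi(a^nw)}\lesssim\frac1s .$$
The last step is Lemma \ref{spread}, applied to the positive harmonic function $\Re\,(1-\bar z\Psi)^{-1}$, whose value at $0$ is $1$. Proposition \ref{roof}(4) now gives $|g(z)|\lesssim s^{-1/2}\|\psi\|$.
\end{proof}

\section{The variation of the multiplier}

We have controlled $u$ inside the disk, while $\dot a$ is read off from the value of $R$ at infinity. We can pass from one to the other because $R$ is a rational function of bounded degree.

\begin{theorem}\label{multiplier}
Let $X\in T_f\B_d$ and suppose that $a\ne0$. If $\e\ge\e_0$, then $|\dot a|\lesssim\|\psi\|$. If $\e\le\e_0$, then
$$|\dot a|\lesssim\e s^{-1/2}\|\psi\| .$$
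\end{theorem}

\begin{proof}
After adding a constant to $W$, we may assume that $W(0)=0$. Write $R=N/(PP^*)$. The leading coefficient of $PP^*$ is $\bar a$, so by Proposition \ref{roof}(1) the coefficient of $z^{2d-2}$ in $N$ has modulus $|\dot a|$. Let $t_0=1/(10dM)$.

\smallskip
\emph{Case 1: $\e\ge\e_0$.} On the disk $|z|\le\frac12$, the Schwarz lemma gives $|f(z)|\le c|z|$ for a constant $c<1$, and $|\psi(z)|\lesssim|z|\,\|\psi\|$. Since $u=-\sum\psi\circ f^n$, we see that $|u(z)|\lesssim|z|\,\|\psi\|$ and $|W|\lesssim\|\psi\|$ on this disk. Therefore
$$N=(P^*)^2\big(b\cdot W\circ f-W\,\partial f\big)$$
is $O(\|\psi\|)$ on this disk, and hence so are its coefficients.

\smallskip
\emph{Case 2: $\e\le\e_0$ and $t\ge t_0$.} Since $t\le1$, Proposition \ref{transfer} and the Schwarz lemma give $|W|\lesssim s^{-1/2}\|\psi\|$ on the disk $|z|\le e^{-M}$. On this disk, \eqref{nearlinear} and \eqref{pointwise} give
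$$|R'|=|F'\psi-F''W|\lesssim|z|\big(\sqrt\e+\e s^{-1/2}\big)\|\psi\|\lesssim|z|\,\e s^{-1/2}\|\psi\|,$$
where we used $s\le\e/t_0$. Since $R(0)=0$, both $R$ and $N$ are $O(\e s^{-1/2}\|\psi\|)$ on this disk. Again the same bound holds for the coefficients of $N$.

\smallskip
\emph{Case 3: $\e\le\e_0$ and $t\le t_0$.} Let $T=Mt$, so $\sqrt\e\le T\le1/(10d)$ and $\e/T\asymp s$. We work in the cylinder $\mathbb C/2\pi\mathbb Z$ with coordinate $\zeta$. The zeros of $PP^*$ have the form $x_j\pm i\e_j$, with $x_j$ real and $0<\e_j\le\e$.

Take the components of the union of the intervals $[x_j-2T,x_j+2T]$, and let $\Delta_1,\dots,\Delta_k$ be the disks which have these components as diameters. These disks are disjoint and have diameter at most $4dT$. They contain all the zeros of $PP^*$, and each zero has distance at least $T$ from every circle $\partial\Delta_l$. Since $R(0)=0$, the residue theorem gives
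\begin{equation}\label{residue}
2\pi|\dot a/a|=2\pi|R(\infty)|\le\sum_{l=1}^k\Big|\oint_{\partial\Delta_l}R\,d\zeta\Big| .
\end{equation}

Fix $l$. Let $\zeta_l$ be the point at height $2T$ above the center of $\Delta_l$, and let $E$ be the disk of radius $T/2$ about $\zeta_l$. Put
$$R_l=R+W(\zeta_l)F'-c_l\in\mathcal R,$$
where the constant $c_l$ is chosen so that $R_l(\zeta_l)=0$. By symmetry, $f$ has equally many zeros and poles in $\Delta_l$. So $\oint_{\partial\Delta_l}F'\,d\zeta=0$, and we may replace $R$ by $R_l$ in the $l$-th term of \eqref{residue}.

On $E$ we have $R_l'=F'\psi-F''\,(W-W(\zeta_l))$. By \eqref{nearlinear}, \eqref{pointwise} and Proposition \ref{transfer},
$$|F'\psi|\lesssim\Big(\frac\e{T^3}\Big)^{1/2}\|\psi\|\qquad\text{and}\qquad
|F''|\,|W-W(\zeta_l)|\lesssim\frac\e{T^3}\,Ts^{-1/2}\|\psi\| .$$
Both bounds are comparable to $s^{1/2}\|\psi\|/T$. Therefore $|R_l|\lesssim s^{1/2}\|\psi\|$ on $E$.

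Write $R_l=N_l/(PP^*)$. In the $z$-plane, $E$ contains a disk of radius comparable to $T$, and $E\cup\Delta_l$ has diameter $O(T)$. Since $N_l$ has bounded degree,
$$\max_{\partial\Delta_l}|N_l|\lesssim\max_E|N_l| .$$
Each zero of $PP^*$ has distance $\gtrsim T$ from $\partial\Delta_l$. Comparing linear factors one at a time gives
$$\max_E|PP^*|\lesssim\min_{\partial\Delta_l}|PP^*| .$$
Hence $|R_l|\lesssim s^{1/2}\|\psi\|$ on $\partial\Delta_l$. Now \eqref{residue} gives $|\dot a|\lesssim Ts^{1/2}\|\psi\|\asymp\e s^{-1/2}\|\psi\|$.
\end{proof}

\section{Returns in degree two}\label{returns}

In this section we give our proof of Ivrii's upper bound. Suppose that $d=2$ and $\e\le\e_0$. After conjugating by a rotation,
$$f(z)=e^{i\theta}z\,\frac{r-z}{1-rz},\qquad F(y)=y+\theta+A(y),\qquad A(y)=-2\arctan\big(\kappa\cot\tfrac y2\big),$$
where $r=e^{-\e}$ and $\kappa=\tanh\frac\e2$. The function $A$ is odd and increases on $(0,2\pi)$. Its derivative is a Poisson kernel, so $A'\ge\kappa$ and
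\begin{equation}\label{poisson}
|A|\lesssim\frac\e{|y|},\qquad A'\asymp\frac\e{\e^2+y^2},\qquad\frac{A'}{F'}\asymp\frac\e{\e+y^2},\qquad|A''|\lesssim\frac{A'}{\e+|y|} .
\end{equation}
In particular $\chi(f)\asymp\sqrt\e$. For the vector $X=\partial/\partial\theta$ we have $\dot F=1$, so \eqref{twisted} becomes
\begin{equation}\label{rotation}
\varphi=-\frac{A''}{F'}\,S,\qquad\text{where}\qquad S=\sum_{n\ge1}\frac1{(F^n)'}=\frac{1+S\circ F}{F'} .
\end{equation}
We first show that $O(1/s)$ steps always give definite expansion.

\begin{lemma}\label{expansion}
For all $y\in\T$, we have $S(y)\lesssim1/s$ and $S(y)\lesssim(\e^2+y^2)/(\e s)$.
\end{lemma}

\begin{proof}
If $t\ge1/(16M)$, then $F'-1\ge\kappa\gtrsim s$, which gives the first bound. Suppose that $t\le1/(16M)$. By Lemma \ref{linearization} and the Schwarz lemma, $|f^n(z)|\le e^{-n\e}$ when $|z|=e^{-Mt}$. Julia's lemma then gives
$$(F^n)'\ge\frac{1-e^{-n\e}}{2Mt}$$
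on $\T$. This is at least $2$ for $n=\lceil8M/s\rceil$. Since $F'\ge1$, the first bound follows. The second follows from the first, \eqref{rotation} and \eqref{poisson}.
\end{proof}

Now suppose that $s^2\le\gamma\e$, where $\gamma$ is a small constant. Write the shortest vector of $\LL$ as $\mu=2\pi(q\nu-p)$, with $p$ and $q\ge1$ coprime. Then
\begin{equation}\label{deep}
q\e\le s,\qquad qs\le\gamma,\qquad\e q^2\le\gamma,\qquad t\le1/q .
\end{equation}
An orbit near $y=0$ returns there after $q$ steps, and we treat this whole passage as one letter. The next lemma says that only its first step has much effect.

\begin{lemma}\label{return}
There exist constants $\gamma,C_1>0$ so that if $s^2\le\gamma\e$ and $|\xi|\le t/2$, then
$$|F^{q-1}(\theta+\xi)-\xi|\le C_1s .$$
\end{lemma}

\begin{proof}
This is clear if $q=1$, so assume that $q\ge2$. Let $x_0=0$, and let $x_j=F^{j-1}(\theta)$ for $1\le j\le q$. Call the parameter \emph{good} if $x_0,\dots,x_{q-1}$ have the same cyclic order as the points $2\pi jp/q$, and all gaps between them have length at least $\pi/q$.

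Suppose that the parameter is good. Then $\sum_{j=1}^{q-1}A'(x_j)\lesssim\e q^2$. So the Blaschke product $B(z)=f^{q-1}(e^{i\theta}z)/z$ satisfies
$$B(1)=e^{ix_q}\qquad\text{and}\qquad|\partial B(1)|=(F^{q-1})'(\theta)-1\lesssim\e q^2 .$$
Let $z_0=e^{-Mt}=\Psi(w)$, where $|w|\le e^{-t}$. Since $|1-a^q|\le s$, the hyperbolic distance from $w$ to $a^qw$ is $O(s/t)$. By the Schwarz lemma, so is the distance from $z_0$ to $f^q(z_0)$. Also $|f(z_0)-e^{i\theta}z_0|\lesssim\e/t=s$, so these two points are at hyperbolic distance $O(s/t)$, and the same is true of their images under $f^{q-1}$. Hence $z_0B(z_0)$ is within hyperbolic distance $O(s/t)$ of $z_0$, and $|B(z_0)-1|\lesssim s$. Julia's lemma gives
$$|B(1)-B(z_0)|^2\lesssim\e q^2\cdot s\cdot t=(\e q)^2\le s^2 .$$
Therefore $|x_q|\lesssim s$.

Choose $q'$ with $pq'\equiv1\bmod q$. Let $\ell_j$ be the length of the gap from $x_j$ to the next point $x_{j+q'}$, with indices taken modulo $q$. Put $A_0=0$ and $A_j=A(x_j)$ for $0<j<q$. We have $x_{j+1}=x_j+\theta+A_j$ for $0\le j<q$, and $|x_q-x_0|\lesssim s$. So
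$$\ell_{j+1}=\ell_j+A_{j+q'}-A_j,$$
except for at most two values of $j$, where there is a further error $O(s)$. These relations initially hold modulo $2\pi$. They hold exactly because all the corrections are smaller than $\pi/q$ when $\gamma$ is small. Since $A$ is monotone and $|A_j|\lesssim\e q$, we have $\sum_j|A_{j+q'}-A_j|\lesssim\e q\le s$. Thus every gap has length $2\pi/q+O(s)$, which exceeds $3\pi/(2q)$ when $\gamma$ is small.

Now replace $\mu$ by $c\mu$, where $0<c\le1$, keeping $p$ and $q$ fixed. The vector $c\mu$ is still shortest, since the covolume is $2\pi c\e$, and our hypothesis still holds. The parameter is good for small $c$, since then $x_j$ is close to $2\pi jp/q$. The good values of $c$ form a closed set, and we have just shown that this set is open. So our original parameter is good, and $|x_q|\lesssim s$.

Finally, $A'\lesssim A'(x_j)$ within distance $1/q$ of $x_j$, for $0<j<q$. Since $|\xi|\le1/(2q)$, induction shows that $F^{j-1}(\theta+\xi)$ lies within $2|\xi|$ of $x_j$, and that the derivative of $F^{j-1}$ between $\theta$ and $\theta+\xi$ is $1+O(\e q^2)$. So
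$$F^{q-1}(\theta+\xi)=x_q+\xi+O(\e q^2t).$$
By \eqref{deep}, $\e q^2t=(\e q)^2/s\le s$, which completes the proof.
\end{proof}

\begin{lemma}\label{window}
For all $y\in\T$, we have $S(y)\lesssim s\e^{-2}(\e+y^2)$.
\end{lemma}

\begin{proof}
Decrease $\gamma$ so that $2C_1^2\gamma\le1$, and let $c_1=\min\{1/4,1/(2C_1)\}$. If $s^2\ge\gamma\e$, the claim follows from Lemma \ref{expansion}. So assume that $s^2\le\gamma\e$. Let $Q(y)=|y|^2+8\e$. Let $\Lambda$ be the maximum of $S/Q$ on $\T$, and suppose that it is attained at $y\in[-\pi,\pi]$. We must show that $\Lambda\lesssim s/\e^2$.

If $|y|\ge c_1t$ or $|y|\le12s$, this follows from the first or second bound in Lemma \ref{expansion} respectively. Otherwise $12\e\le|y|\le\frac14$, and the formula for $A$ gives
$$yA(y)\le-\e,\qquad|A(y)|\le\frac{2\e}{|y|},\qquad A'(y)\ge\frac\e{y^2}.$$
In particular, $|y+A(y)|\le t/4+t/6$. By Lemma \ref{return}, $F^q(y)=y+A(y)+\beta$ with $|\beta|\le C_1s$. Hence
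$$|F^q(y)|^2\le y^2-2\e+2C_1c_1\e+\frac{8\e^2}{y^2}+2C_1^2s^2\le y^2+\frac{8\e^2}{y^2} .$$
It follows that $F'(y)Q(y)\ge Q(F^q(y))+\e$. On the other hand,
$$\Lambda F'(y)Q(y)=1+S(F(y))\le q+S(F^q(y))\le q+\Lambda Q(F^q(y)) .$$
Therefore $\Lambda\le q/\e\le s/\e^2$.
\end{proof}

\begin{proposition}\label{upper}
If $d=2$ and $\e\le\e_0$, then $\PP(\partial/\partial\theta,\partial/\partial\theta)\lesssim s\,\e^{-5/2}$.
\end{proposition}

\begin{proof}
By \eqref{poisson} and \eqref{rotation},
$$|\varphi(y)|\lesssim\frac{\e\,S(y)}{(\e+y^2)(\e+|y|)} .$$
Lemma \ref{expansion} gives $|\varphi|\lesssim1/\e$ when $|y|\le s$, and Lemma \ref{window} gives $|\varphi|\lesssim s/(\e|y|)$ when $|y|\ge s$. So $\|\varphi\|^2\lesssim s/\e^2$. Now apply Proposition \ref{roof}(3) and the estimate $\chi(f)\asymp\sqrt\e$.
\end{proof}

\section{Main Theorem}

We can now compare the pressure metric with the model.

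\begin{theorem}\label{main}
For every $d\ge2$ there exists $c_d>0$ so that if $X\in T_f\B_d$ and $\dot a$ is the derivative of the multiplier along $X$, then
$$\PP(X,X)\ge c_d\,\rho(\dot a)^2.$$
If $d=2$, then $\PP$ is comparable to $\rho^2$.
\end{theorem}

\begin{proof}
By continuity we may assume that $a\ne0$. If $\e\ge\e_0$, then $\rho(\dot a)\asymp|\dot a|$ and $\chi(f)\le\log d$. So the lower bound follows from Theorem \ref{multiplier} and Proposition \ref{roof}(3). If $\e\le\e_0$, then \eqref{scales}, Theorem \ref{multiplier} and \eqref{basic} give
$$\rho(\dot a)^2\asymp s\,\e^{-5/2}|\dot a|^2\lesssim\frac{\|\psi\|^2}{\sqrt\e}\lesssim\frac{\|\psi\|^2}{\chi(f)}=\frac12\,\PP(X,X).$$

Suppose that $d=2$. On the compact set $\{\e\ge\e_0\}$, the upper bound follows from continuity. Elsewhere, by Corollary \ref{hermitian}, it suffices to check it on the vector $\partial/\partial\theta$. For this vector it is Proposition \ref{upper}.
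\end{proof}

\begin{corollary}\label{completion}
The metric completion of $(\B_2,\PP)$ is obtained by adding exactly one point for each root of unity. It is quasi-isometric to the quotient of the Farey graph by integer translations.

For every $d\ge 2$, the space $(\B_d,\PP)$ has infinite diameter, and along any Cauchy sequence the multiplier converges to a point of $\D$ or to a root of unity.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the multiplier is a Lipschitz map from $(\B_d,\PP)$ onto $(\D,\rho)$, and is bilipschitz when $d=2$. Now apply Lemma \ref{model}.
\end{proof}

\section{The metric in higher degree}

In this section we use the formula $\PP(X,X)=\|\varphi\|^2/\chi(f)$ to answer McMullen's questions when $d\ge3$.

\begin{theorem}\label{higher}
If $d\ge3$, then $\PP$ is a Hermitian metric on $\B_d$ which is incomplete and is not K\"ahler.
\end{theorem}

\begin{proof}
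The metric is Hermitian by Corollary \ref{hermitian}.

To see that it is incomplete, consider the path
$$f(z)=z^{d-1}\frac{z-r}{1-rz},\qquad r=e^{-\delta},\quad 0<\delta\le\tfrac12,$$
which leaves every compact set as $\delta\to0$. Here $F(y)=(d-1)y+\pi+A(y)$, where $A$ is the function of Section \ref{returns} with $\delta$ in place of $\e$. So $F'\ge2$, and the estimates \eqref{poisson} hold with $\delta$ in place of $\e$.

Let $X=\delta\,\partial/\partial\delta$. Since $\partial A/\partial\kappa=-A'\sin y/\kappa$, we have $|\dot F|\lesssim|y|A'$ and $|\dot F'|\lesssim A'$. In particular $|\dot F|/F'\lesssim\min\{|y|,\sqrt\delta\}$, so the series in \eqref{twisted} gives $|U|\lesssim\sqrt\delta$. Substituting this into $U=(U\circ F-\dot F)/F'$ gives $|U(y)|\lesssim\delta+|y|$. Therefore
$$|\varphi|\lesssim\frac{A'}{F'}\Big(1+\frac{|U|}{\delta+|y|}\Big)\lesssim\frac\delta{\delta+y^2},$$
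and $\|\varphi\|^2\lesssim\sqrt\delta$. Since $\chi(f)\ge\log2$, the length of the path is at most a constant times $\int_0^{1/2}\delta^{-3/4}\,d\delta$, which is finite.

\medskip

It remains to show that the fundamental form of $\PP$ is not closed. Let $e_k(y)=e^{iky}$, and let $\mathcal H$ be the Hilbert transform, so that $\mathcal He_k=-i\operatorname{sgn}(k)e_k$. Since $\psi_{JX}=i\psi_X$, we have $\varphi_{JX}=-\mathcal H\varphi_X$. So the fundamental form is, up to sign, $\sigma/\chi$, where
$$\sigma(X,Y)=\int\varphi_X\,\mathcal H\varphi_Y\,dm .$$
The function $\chi$ has a maximum at $z^d$, so it suffices to show that $\mathrm d\sigma\ne0$ at $z^d$.

Let $X$, $Y$ and $Z$ be constant vector fields in the coefficients of $P$. At $z^d$ we identify each of them with the corresponding function $\dot F$. These functions are the real trigonometric polynomials with frequencies $\pm1,\dots,\pm(d-1)$. At this point
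$$\varphi_X=\frac{X'}d\qquad\text{and}\qquad U_X(y)=-\sum_{n\ge0}\frac{X(d^ny)}{d^{n+1}} .$$
The function $U_X$ depends continuously on $f$ in the uniform norm, and $F''=0$ at $z^d$. So we may differentiate the formula for $\varphi_X$ in \eqref{twisted} along $Z$, obtaining
$$\partial_Z\varphi_X=\frac{(\partial_Z\partial_XF)'}d-\frac{X'Z'}{d^2}+\frac{Z''U_X}d .$$
The first two terms are symmetric in $X$ and $Z$. Therefore
\begin{align*}
\mathrm d\sigma(X,Y,Z)&=\sum_{\rm cyclic}\int(\partial_Z\varphi_X-\partial_X\varphi_Z)\,\mathcal H\varphi_Y\,dm\\
&=\frac1{d^2}\sum_{\rm cyclic}\int(Z''U_X-X''U_Z)\,\mathcal HY'\,dm .
\end{align*}

Extend this expression to be complex trilinear. If $(X,Y,Z)=(e_j,e_k,e_l)$, then
$$\int Z''U_X\,\mathcal HY'\,dm=l^2|k|\sum_{n\ge0,\ jd^n+k+l=0}d^{-n-1}.$$
We must take the alternating sum of this quantity over the permutations of $(j,k,l)$. Choose the frequencies $-1$, $1$ and $d-1$, which are distinct since $d\ge3$. The only solutions of $jd^n+k+l=0$ have $j=-1$, $n=1$ and $\{k,l\}=\{1,d-1\}$. Hence
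$$\mathrm d\sigma(e_{-1},e_1,e_{d-1})=\frac{(d-1)^2-(d-1)}{d^4}=\frac{(d-1)(d-2)}{d^4}\ne0 .\qedhere$$
\end{proof}

\end{document}
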